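\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,geometry,hyperref}
\setlist[enumerate,1]{label=(\arabic*)}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand\R{\mathbb R}
\newcommand\Mu{\widetilde{\mathrm M}}
\newcommand\B{\mathcal B}
\newcommand\Q{\mathcal Q}
\newcommand\Hm{\mathcal H^{d-1}}
\newcommand\BV{\mathrm{BV}}
\newcommand\dd{\,\mathrm d}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\var{var}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Div{div}

\begin{document}

\title{The Asymptotically Sharp Endpoint Variation Bound for the Uncentered Hardy-Littlewood Maximal Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C_d$ be the smallest constant such that the uncentered Hardy-Littlewood maximal operator over Euclidean balls satisfies $\var\Mu f\leq C_d\var f$ for all $f\in\BV(\R^d)$. We prove that $C_d$ is finite in every dimension and that
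\[
C_d=(\kappa+o(1))\sqrt d\,2^d
\]
as $d\to\infty$, where $\kappa\approx0.56$ is given by an explicit Gaussian integral. The characteristic function of a ball attains this asymptotic value. The proof uses a quantitative form of the fact that a function of bounded variation is monotone at most places and scales, the divergence theorem for a vector field on a power diagram, and a weighted isoperimetric inequality with asymptotically sharp constant.
\end{abstract}

\section{Introduction}

For $f\in L^1_{\mathrm{loc}}(\R^d)$ and a ball $B$ write $f_B=\fint_B|f|$. We study the uncentered maximal function
\[
\Mu f(x)=\sup_{B\ni x}f_B,
\]
where $B$ runs through all Euclidean balls containing $x$, and the smallest constant $C_d\in[1,\infty]$ such that
\begin{equation}\label{eq_goal}
\var\Mu f\leq C_d\var f\qquad\text{for all }f\in\BV(\R^d).
\end{equation}

Kinnunen \cite{Ki} showed that maximal operators are bounded on $W^{1,p}(\R^d)$ for $p>1$, and Haj\l asz and Onninen \cite{HO} asked whether the gradient estimate survives at $p=1$. On the line the answer is due to Tanaka \cite{Ta} for the uncentered operator and to Kurka \cite{Ku} for the centered one. Aldaz and P\'erez L\'azaro \cite{AP} found the best constant $C_1=1$.

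In higher dimensions, bounds of the type \eqref{eq_goal} were obtained for block decreasing functions \cite{AP2}, for radial functions \cite{Lu} and for characteristic functions \cite{W1}. Weigt also proved them for all functions when balls are replaced by dyadic cubes \cite{W2} or by cubes \cite{W4}. In \cite{W3} he settled the endpoint for the fractional maximal operators of every order $\alpha>0$. That argument relies on the fact that a fractional maximal function ignores certain small balls, which is no longer true for $\alpha=0$. Recently the endpoint bound for the centered operator was established by OpenAI \cite{OA} in the plane and by Long \cite{Lo} in all dimensions. These works leave \eqref{eq_goal} open for $d\geq2$.

Carneiro and Weigt \cite{CW} raised the question of how the best constants in such inequalities depend on the dimension. For the centered operator they found the order $\sqrt d\log d$ on radially decreasing functions and on radial characteristic functions. We answer this question for the uncentered operator and arbitrary functions, including the leading constant. Define
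\[
\Psi(h)=\frac1{\sqrt{2\pi}}\int_h^\infty e^{-t^2/2}\dd t,\qquad
m(u)=\sup_{h\in\R}e^{uh-u^2}\Psi(h),\qquad
\kappa=\int_0^\infty m(u)\dd u.
\]
Numerically $\kappa\approx0.56$.

\begin{theo}\label{theo_main}
There is an absolute constant $C$ such that $C_d\leq Cd^82^d$ for all $d\geq2$. Moreover,
\[
\lim_{d\to\infty}\frac{C_d}{\sqrt d\,2^d}
=\lim_{d\to\infty}\frac1{\sqrt d\,2^d}\,\frac{\var\Mu1_{B(0,1)}}{\var1_{B(0,1)}}
=\kappa.
\]
\end{theo}

In other words, no function of bounded variation beats the characteristic function of a ball by more than a factor $1+o(1)$.

\begin{rem}
We do not determine $C_d$ for any fixed $d\geq2$, and we do not claim that balls are exact extremizers. The proof gives no rate of convergence.
\end{rem}

In Section~\ref{sec_setup} we prove the lower bound and reduce the upper bound to finite families of balls. The plan for the upper bound is as follows. We sort the balls into families $\B_R$ whose radii are close to $R$. Suppressing error terms, we show
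\begin{align*}
\var\Mu f
&\leq(1+o(1))\sum_R\frac d{2R}\int\max_{y\in B\in\B_R}\fint_BD_R^+\dd y\\
&=(1+o(1))\sum_R\frac d{2R}\int D_R^+W_R\\
&\leq(\kappa+o(1))\sqrt d\,2^d\var f.
\end{align*}

The function $D_R^+$ is constructed in Section~\ref{sec_monotone}. It measures how far $f$ is from being monotone at scale $R$. If it vanishes, together with a companion $D_R^-$, then every ball of that scale is nearly contained in a larger ball whose mean and median are at least as large as its own mean. Such larger balls contribute only about $3^{d/2}\var f$ to the variation.

The second step linearizes the maximum and defines a weight $W_R$. Weights are the subject of Section~\ref{sec_weights}. They are large only on sparse sets, and the constant $\kappa$ describes their profile on those sets.

The first step is carried out in Section~\ref{sec_balls}. The perimeter of a union of balls of radius $R$ is at most $d/R$ times its volume, but this loses a factor $2$. The balls that matter are pinned at the point opposite to their exposed boundary, so that their union behaves like a ball of radius $2R$. We recover the factor $2$ with a monotone map that contracts the set of these opposite points.

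\begin{rem}
Several ideas are borrowed. The approach through level sets, the separate treatment of balls in which a level set has large density, and the shrinking of such balls go back to Weigt \cite{W1,W2,W4}; see also \cite{W5}. Telescoping the cancellation in $\nabla f$ over scales is also part of the proofs in \cite{OA,Lo}, though we use no result from there. The auxiliary minimization problem in Lemma~\ref{lem_sparse} is that of Chan and Esedo\u glu \cite{CE}. The second moment argument in Lemma~\ref{lem_profile} is that of Diaconis and Freedman \cite{DF}. The shifted grids are from \cite{Ch}, and for power diagrams see \cite{Au}.
\end{rem}

\section{Reformulation}\label{sec_setup}

Let $d\geq2$. Balls are open. We write $|E|$ for the Lebesgue measure, $P(E)=\var1_E$ for the perimeter, $\omega_d=|B(0,1)|$, and $N_t(A)$ for the open $t$-neighborhood of $A$. We freely use the coarea formula, lower semicontinuity, the divergence theorem and the usual rules for perimeters of unions and intersections, see \cite{Ma}. The isoperimetric inequality reads
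\begin{equation}\label{eq_iso}
|G|\leq\frac sdP(G)\qquad\text{if }|G|\leq\omega_ds^d.
\end{equation}
By Fubini's theorem, for every $L>0$,
\begin{equation}\label{eq_average}
\frac1{\omega_dL^d}\int P(G\cap B(w,L))\dd w\leq P(G)+\frac dL|G|.
\end{equation}
The marginals of a ball are even and unimodal. Hence, for a unit vector $e$ and $0\leq\theta\leq1$,
\begin{equation}\label{eq_cap}
|\{z\in B(c,r):(z-c)\cdot e>-\theta r\}|\geq\tfrac{1+\theta}2|B(c,r)|.
\end{equation}
For $y\in B=B(c,r)$ we call $y^*_B=2c-y$ the \emph{antipode} of $y$. The parallelogram law gives
\begin{equation}\label{eq_para}
|z-y|^2+|z-y_B^*|^2\leq4r^2\qquad\text{for }y,z\in B.
\end{equation}

Fix an integer $n\geq1$ and put $q=2^{1/n}$. A \emph{scale} is a number $R\in q^{\mathbb Z}$. We abbreviate
\[
\Gamma=\sqrt d\,2^d,\qquad\Lambda=3d\,2^d,\qquad\eps=d^{-4/3},\qquad J=\lfloor d^{1/3}\rfloor,
\]
and at scale $R$ we put
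\[
\tau=\eps R/10,\qquad L=d^{-1/3}R.
\]
The constants $C$, and those implicit in $\lesssim$, depend only on $q$. In particular they do not depend on $d$. The symbol $o(1)$ and the phrase ``for large $d$'' refer to $d\to\infty$ with $q$ fixed, uniformly in all other data.

\subsection{The Characteristic Function of a Ball}

\begin{lem}\label{lem_m}
The function $m$ is continuous and nonincreasing on $(0,\infty)$, and $m(u)\leq e^{-u^2/2}$.
\end{lem}
\begin{proof}
The bound is Chernoff's inequality. Since $u^2+\log m(u)$ is convex and finite, $m$ is continuous. The supremum is attained at an $h$ with $-\Psi'(h)=u\Psi(h)$. As $-\Psi'(h)>h\Psi(h)$, we have $h<u$. For $0<u'<u$ this gives $u'h-u'^2>uh-u^2$, and so $m(u')\geq m(u)$.
\end{proof}

\begin{lem}\label{lem_lower}
We have $\var\Mu1_{B(0,1)}\geq(\kappa-o(1))\Gamma\,P(B(0,1))$.
\end{lem}
\begin{proof}
Write $\Mu1_{B(0,1)}(x)=g(|x|)$. This function is bounded and decays like $|x|^{-d}$. Testing with truncations of $x/|x|$ and substituting $t=\sqrt d/u$ gives
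\[
\frac{\var\Mu1_{B(0,1)}}{P(B(0,1))}\geq(d-1)\int_0^\infty g(t)t^{d-2}\dd t=\frac{d-1}{\sqrt d}\int_0^\infty t^dg(t)\dd u.
\]
Fix $u>0$, $h\in\R$ and a unit vector $e$, and put $\eta=h/\sqrt d$. For large $d$ consider the ball whose boundary passes through $te$ and through $\{z:|z|=1,\ z\cdot e=\eta\}$. Its center is $\frac{t^2-1}{2(t-\eta)}e$, and its radius $r$ satisfies
\[
\frac{2r}t=1+\frac{1-t\eta}{t(t-\eta)}=1+\frac{u^2-uh+o(1)}d.
\]
It contains the cap $\{z\in B(0,1):z\cdot e>\eta\}$, whose relative volume tends to $\Psi(h)$. Hence $\liminf_d2^{-d}t^dg(t)\geq e^{uh-u^2}\Psi(h)$. Take the supremum over $h$ and apply Fatou's lemma.
\end{proof}

\subsection{Finite Families of Balls}

\begin{pro}\label{pro_finite}
Let $0\leq f\in C_c^\infty(\R^d)$ and let $\B$ be a finite set of balls. There is a function $F$ with $\max_{B\in\B}f_B1_B\leq F\leq\Mu f$ such that
\[
\var F\lesssim d^82^d\var f\qquad\text{and}\qquad\var F\leq(q^2\kappa+o(1))\Gamma\var f.
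\]
\end{pro}

We prove Proposition~\ref{pro_finite} in Section~\ref{subsec_end}.

\begin{proof}[Proof of Theorem~\ref{theo_main}]
Let $\B$ increase to the set of all balls with rational center and radius. Then $F\to\Mu f$ boundedly and pointwise, so both estimates hold for $\Mu f$ by lower semicontinuity. For general $f\in\BV(\R^d)$ choose $0\leq f_k\in C_c^\infty(\R^d)$ with $f_k\to|f|$ in $L^{d/(d-1)}$ and $\var f_k\to\var|f|\leq\var f$. Then $\Mu f_k\to\Mu f$ in $L^{d/(d-1)}$, and we use lower semicontinuity again. Taking $n=1$ gives $C_d\leq Cd^82^d$. Letting $n\to\infty$ gives $\limsup_dC_d/\Gamma\leq\kappa$. Lemma~\ref{lem_lower} completes the proof.
\end{proof}

From now on $f$ and $\B$ are as in Proposition~\ref{pro_finite}. For $t>0$ and a scale $R$ we set
\[
E_t^+=\{f>t\},\qquad E_t^-=\{f\leq t\},\qquad\B_R=\{B\in\B:R\leq r(B)<qR\}.
\]

\section{Almost Monotone Functions}\label{sec_monotone}

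The estimates in this section hold for all $d\geq2$ and lose only powers of $d$.

\subsection{Choosing Directions}

For a cube $Q$ used at scale $R$ let $Q^\circ=\{z:B(z,180dR)\subset Q\}$.

\begin{lem}\label{lem_directions}
For each scale $R$ there is a countable set $\Q_R$ of cubes, and for each $Q\in\Q_R$ there are a unit vector $\nu_Q$ and a number $e_Q\geq0$, with the following properties.
\begin{enumerate}
\item Every ball of radius $200dR$ is contained in some $Q\in\Q_R$.
\item If $v\cdot\nu_Q\geq2\tau$ and $|v|\leq50dR$, then
\[
\int_{N_{2\tau}(Q^\circ)}(f(z)-f(z+v))_++(f(z-v)-f(z))_+\dd z\lesssim d^{10/3}R\,e_Q.
\]
\item $\sum_R\sum_{Q\in\Q_R}e_Q\lesssim d\log(2d)\var f$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $N$ be the smallest integer with $2^N\geq10^5d^4$. For $k\in\mathbb Z$ let $\psi_k$ be the uniform probability density on the cube of side $2^k$ centered at $0$. Put
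\[
f_k=f*\psi_k*\psi_{k-N}*\psi_{k-2N}*\cdots,\qquad V_k=\var f_k.
\]
Then $V_{k+N}\leq V_k\leq\var f$.

Given $R$, let $k$ be the largest integer with $2^k\leq\tau/(8\sqrt d)$. Then $\ell=2^{k+N}\geq600d^2R$. Let $\Q_R$ consist of a grid of cubes of side $\ell$ and its translates by $\frac{i\ell}{d+1}(1,\dots,1)$ for $i=1,\dots,d$. Each coordinate of a given point is at distance less than $\ell/(2d+2)$ from the grid hyperplanes for at most one of these $d+1$ grids. This proves (1). The average of $\sum_{Q\in\Q_R}|\int_Q\nabla f_k|$ over all common translations of the grids is $(d+1)V_{k+N}$. We fix a translation for which the sum is at least this large.

Choose $\nu=\nu_Q$ with $\nu\cdot\int_Q\nabla f_k=|\int_Q\nabla f_k|$. For $j\geq0$ let $g_j=f_{k-jN}$ and $w_j=1_Q*\psi_k*\dots*\psi_{k-(j-1)N}$, with $w_0=1_Q$. Define
\[
e_j=\int w_j\,(|\nabla g_j|-\nu\cdot\nabla g_j)=\int w_j|\nabla g_j|-\Bigl|\int_Q\nabla f_k\Bigr|,\qquad e_Q=\sum_{j\geq0}2^{-j}e_j.
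\]
Summing over the cubes we get
\[
\sum_{Q\in\Q_R}e_Q\leq(d+1)\sum_{j\geq0}2^{-j}(V_{k-jN}-V_{k+N}).
\]
Each $k$ comes from $n$ scales, and $\sum_k(V_{k-jN}-V_{k+N})\leq(j+1)N\var f$. This proves (3).

For (2), let $x\cdot\nu>0$ and $\theta=|x|^2/(2x\cdot\nu)$. Expanding $|x+\theta(a-\nu)|^2\geq0$ for unit vectors $a$ shows that $-x\cdot a\leq\theta(|a|-\nu\cdot a)$ for all $a\in\R^d$. Integration along segments yields
\begin{equation}\label{eq_segment}
\int_T(g_j(z)-g_j(z+x))_+\dd z\leq\frac{|x|^2}{2x\cdot\nu}\,e_j\qquad\text{if }w_j=1\text{ on }T+[0,x].
\end{equation}
Put $a_j=\sqrt d\,2^{k-jN}$ and $b_j=\sum_{i\geq j}a_i$, so that $b_0\leq v\cdot\nu/4$. Since $g_j\to f$ uniformly,
\begin{align*}
f(z)-f(z+v)
&=\sum_{j\geq0}\bigl[g_{j+1}(z+b_{j+1}\nu)-g_j(z+b_j\nu)\bigr]+\bigl[g_0(z+b_0\nu)-g_0(z+v-b_0\nu)\bigr]\\
&\quad+\sum_{j\geq0}\bigl[g_j(z+v-b_j\nu)-g_{j+1}(z+v-b_{j+1}\nu)\bigr].
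\end{align*}
The middle bracket is a difference as in \eqref{eq_segment} with $x=v-2b_0\nu$, and here $|x|^2/(2x\cdot\nu)\leq|v|^2/(v\cdot\nu)$. Because $g_j=g_{j+1}*\psi_{k-jN}$, the $j$th term of either sum is an average of such differences of $g_{j+1}$ with $|x-a_j\nu|\leq a_j/2$. For these, $|x|^2/(2x\cdot\nu)\leq a_j$.

All segments lie within distance $2|v|$ of $z$, and $w_j=1$ at the points of $Q$ with distance at least $2^k$ from $\partial Q$. So \eqref{eq_segment} applies for $z\in N_{2\tau}(Q^\circ)$ and for $z\in N_{2\tau}(Q^\circ)-v$. Each of the two integrals in (2) is therefore at most
\[
\frac{|v|^2}{v\cdot\nu}e_0+2\sum_{j\geq0}a_je_{j+1}\lesssim\frac{|v|^2}{v\cdot\nu}e_Q\lesssim d^{10/3}R\,e_Q.\qedhere
\]
\end{proof}

\subsection{A Pointwise Estimate}

For $Q\in\Q_R$ write $v^\perp$ for the component of $v$ orthogonal to $\nu=\nu_Q$, and consider the cylinders
\begin{align*}
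K_0&=\{v:4\tau\leq v\cdot\nu\leq6\tau,\ |v^\perp|\leq17dR\},\\
K_1&=\{v:4\tau\leq v\cdot\nu\leq17R,\ |v^\perp|\leq17(d+1)R\},\\
K_2&=\{v:2\tau\leq v\cdot\nu\leq18R,\ |v^\perp|\leq17(d+2)R\}.
\end{align*}
Note that $|K_2|\lesssim d^{4/3}|K_0|$. Define
\[
\Omega^\pm_{t,R}=\bigcup_{Q\in\Q_R}\bigl\{z\in Q^\circ:|(z\pm K_1)\cap E_t^\mp|\geq|K_0|/2\bigr\},\qquad
D_R^\pm=\int_0^\infty1_{E_t^\pm\cap\Omega^\pm_{t,R}}\dd t.
\]

\begin{lem}\label{lem_defect}
If $Q\in\Q_R$ and $z,z'\in Q^\circ$ satisfy $|z'-z|\leq17R$ and $(z'-z)\cdot\nu_Q\geq\eps R$, then
\begin{equation}\label{eq_pointwise}
f(z)-f(z')\leq D_R^+(z)+D_R^-(z').
\end{equation}
Moreover, for both signs,
\begin{equation}\label{eq_carleson}
\sum_R\frac1R\int D_R^\pm\leq\sum_R\frac1R\int_0^\infty|E_t^\pm\cap N_{2\tau}(\Omega^\pm_{t,R})|\dd t\lesssim d^6\var f.
\end{equation}
\end{lem}
\begin{proof}
Let $f(z')\leq t<f(z)$. The cylinder $z+K_0$ is contained both in $z+K_1$ and in $z'-K_1$. At least half of it lies in $E_t^-$, or at least half of it lies in $E_t^+$. So $z\in\Omega_{t,R}^+$ or $z'\in\Omega_{t,R}^-$. Integrating over $t$ gives \eqref{eq_pointwise}.

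If $z\in N_{2\tau}(\Omega^\pm_{t,R})$, then for some $Q\in\Q_R$ we have $z\in N_{2\tau}(Q^\circ)$ and $|(z\pm K_2)\cap E_t^\mp|\geq|K_0|/2$. Hence
\[
\int_0^\infty|E_t^\pm\cap N_{2\tau}(\Omega^\pm_{t,R})|\dd t\leq\sum_{Q\in\Q_R}\frac2{|K_0|}\int_{K_2}\int_{N_{2\tau}(Q^\circ)}\bigl(\pm(f(z)-f(z\pm v))\bigr)_+\dd z\dd v.
\]
By Lemma~\ref{lem_directions} the right-hand side is $\lesssim d^{14/3}R\sum_{Q\in\Q_R}e_Q$, and \eqref{eq_carleson} follows.
\end{proof}

\subsection{Comparison Balls}

For each $B=B(c,r)\in\B_R$ fix a cube $Q\in\Q_R$ that contains $B(c,200dR)$, and let $\nu=\nu_Q$. For $j=1,\dots,J$ put $l_j=3+j/J$ and
\[
B^\circ=B(c,r-\eps R),\qquad B_j=B\bigl(c+((l_j-1)r+\eps R)\nu,\ l_jr\bigr).
\]
Then $B^\circ\subset B_j$, and $B\cup B_j\subset Q^\circ$. Let $B'$ be one of the balls $B_j$ on which the average of $D_R^-$ is smallest. Define
\[
\delta^+(B)=\fint_BD_R^+,\qquad\delta^-(B)=\fint_{B'}D_R^-,\qquad a(B)=f_B-\delta^+(B)-6\delta^-(B).
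\]

\begin{lem}\label{lem_comparison}
We have $f_{B'}\geq a(B)$, and $f\geq a(B)$ on at least half of $B'$.
\end{lem}
\begin{proof}
Write $B'=B(c',lr)$. Points of $B$ and $B'$ are at distance at most $17R$. The map $Tz=c'+l(z-c)$ sends $B$ onto $B'$, and $(Tz-z)\cdot\nu\geq\eps R$ for $z\in B$. Averaging \eqref{eq_pointwise} gives $f_B-f_{B'}\leq\delta^+(B)+\delta^-(B)$.

The points $z'\in B'$ with $(z'-c')\cdot\nu>-(l-2)r$ fill at least $2/3$ of $B'$ by \eqref{eq_cap}. They satisfy $(z'-z)\cdot\nu\geq\eps R$ for all $z\in B$, and so $f(z')\geq f_B-\delta^+(B)-D_R^-(z')$. Finally, $D_R^-\leq6\delta^-(B)$ on at least $5/6$ of $B'$.
\end{proof}

The function in Proposition~\ref{pro_finite} will be
\begin{equation}\label{eq_F}
F=\max\Bigl\{f,\ \max_{B\in\B}f_B1_B,\ \max_{B\in\B}a(B)1_{B'}\Bigr\}.
\end{equation}
By Lemma~\ref{lem_comparison} it satisfies $F\leq\Mu f$.

\section{Weights}\label{sec_weights}

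Let $1<b\leq9$. A \emph{selection} at scale $R$ with ratio $b$ is a measurable map $y\mapsto B_y$ from a set $Y\subset\R^d$ to a finite set of balls, such that $y\in B_y$ and the radius $r_y$ of $B_y$ lies in $[R,bR]$. We write $y^*$ for the antipode of $y$ in $B_y$. Integrals in $y$ are taken over $Y$. The weight of the selection is
\[
W(z)=\int\frac{1_{B_y}(z)}{|B_y|}\dd y,\qquad\text{so that}\qquad\int gW=\int\Bigl(\fint_{B_y}g\Bigr)\dd y.
\]
A \emph{$b$-weight} at scale $R$ is a finite convex combination of such functions.

\begin{lem}\label{lem_basic}
For every selection, every $z\in\R^d$ and all $\theta,t>0$ we have, with $c_0=1/648$,
\begin{align}
\int_{|y-z|\leq2\theta r_y}\frac{\mathrm dy}{|B_y|}&\leq\theta^d\Lambda,\label{eq_basic}\\
\int_{|y^*-z|\geq t}\frac{1_{B_y}(z)}{|B_y|}\dd y&\leq e^{-c_0dt^2/R^2}\Lambda.\label{eq_far}
\end{align}
In particular every weight is bounded by $\Lambda$.
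\end{lem}
\begin{proof}
In \eqref{eq_basic} we have $|y-z|\leq18\theta R$ and $r_y\geq\max\{R,|y-z|/(2\theta)\}$. Polar coordinates give the bound $(2\theta)^d(1+d\log9)\leq\theta^d\Lambda$. By \eqref{eq_para}, the integrand in \eqref{eq_far} vanishes unless $|y-z|^2\leq4r_y^2(1-t^2/(324R^2))$. Now use \eqref{eq_basic}.
\end{proof}

In the rest of this section $d$ is large.

\subsection{The Gaussian Profile}

\begin{lem}\label{lem_profile}
Let $G$ be a subset of a ball of radius $L$ with $|G|=\omega_ds^d>0$, and put $u=s\sqrt d/(2R)$.
\begin{enumerate}
\item Every $9$-weight $W$ at scale $R$ satisfies $\fint_GW\lesssim e^{-c_0u^2}d\,2^d$.
\item Fix $K>1$. Uniformly for $u\in[1/K,K]$, every $q$-weight $W$ at scale $R$ satisfies
\[
\fint_GW\leq(m(u/q)+o(1))\,d\,2^d\log q.
\]
\end{enumerate}
\end{lem}
\begin{proof}
By linearity we may assume that $W$ comes from a single selection. In (1) we may assume $u\geq1$, so in both cases $s\geq L/d$. Choose $Z\subset G$ with $|Z|=e^{-\sqrt d}|G|$ such that $W\leq\inf_ZW$ on $G\setminus Z$. Then $\fint_GW\leq\inf_ZW+e^{-\sqrt d}\Lambda$.

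\emph{Step 1: a subset that is spread out.} Put $\alpha=d^{5/6}$, and choose a ball $B(p,\rho)$ that maximizes $|Z\cap B(p,\rho)|/\rho^\alpha$. After a translation $p=0$. Comparing with the ball of radius $L$ that contains $Z$, we find $\rho\leq L$ and $\omega_d\rho^d\geq|Z|(\rho/L)^\alpha$. Thus $(\rho/s)^{d-\alpha}\geq e^{-\sqrt d}d^{-\alpha}$, which gives
\[
\rho\geq(1-o(1))s.
\]
Let $\mu$ be the uniform probability measure on $Z\cap B(0,\rho)$, and let $\rho_1=(1-d^{-1/12})\rho$. By maximality,
\begin{equation}\label{eq_spread}
\mu(B(x,\rho_1))\leq(\rho_1/\rho)^\alpha\leq e^{-d^{3/4}}\qquad\text{for all }x\in\R^d.
\end{equation}
Put $\hat B_y=B_y\setminus(B(0,\rho_1)\cup B(y^*,\rho_1))$. We have $\mu(B_y)=0$ unless $|y|\leq2r_y+L$. So \eqref{eq_spread} and \eqref{eq_basic} with $\theta=1+L/(2R)$ give
\[
\inf_ZW\leq\int\frac{\mu(B_y)}{|B_y|}\dd y\leq\int\frac{\mu(\hat B_y)}{|B_y|}\dd y+2e^{-d^{3/4}+d^{2/3}/2}\Lambda.
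\]
Therefore
\begin{equation}\label{eq_hat}
\fint_GW\leq\int\frac{\mu(\hat B_y)}{|B_y|}\dd y+2e^{-\sqrt d}\Lambda.
\end{equation}
By Fubini's theorem and \eqref{eq_far}, the integral on the right is at most $e^{-c_0d\rho_1^2/R^2}\Lambda$. Since $d\rho_1^2/R^2\geq u^2$ and $u\leq d^{1/6}$, this proves (1).

\emph{Step 2: reduction to marginals.} For (2) it suffices to consider a sequence of dimensions and data along which $u\to u_\infty$ and $\rho\sqrt d/(2R)\to v\in[u_\infty,\infty]$. If $v=\infty$, the bound just obtained is $o(\Lambda)$. So assume $v<\infty$. For a unit vector $e$ put
\[
H_e(h)=\mu\{z:\sqrt d\,e\cdot z\geq\rho h\}.
\]
Write $y=te$ with $t>0$, and $r=r_y$. For $z\in\hat B_y$ we have $|z|\geq\rho_1$, and $|z-y|^2+\rho_1^2\leq4r^2$ by \eqref{eq_para}. Hence $t^2-2te\cdot z+2\rho_1^2\leq4r^2$. If $h$ is defined by $t^2-4r^2=2t\rho h/\sqrt d-2\rho_1^2$, this means $\mu(\hat B_y)\leq H_e(h)$. Moreover,
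\[
\Bigl(\frac t{2r}\Bigr)^d\leq\exp\Bigl(\frac d2\cdot\frac{t^2-4r^2}{4r^2}\Bigr)=\exp\Bigl(\beta h-\frac{d\rho_1^2}{4r^2}\Bigr),\qquad\text{where }\beta=\frac t{2r}\cdot\frac{\rho\sqrt d}{2r}.
\]
Let $I=[\beta_0,\beta_1]\subset(0,\infty)$ contain $[v/q,v]$ in its interior. There are three cases.
\begin{itemize}
\item If $t/(2r)>1+d^{-1/3}$, then $\mu(B_y)=0$.
\item If $t/(2r)<1-d^{-1/3}$, then $(t/(2r))^d=o(1)$.
\item Otherwise $\beta\in I$ and $d\rho_1^2/(4r^2)=\beta^2+o(1)$.
\end{itemize}
In all cases,
\[
\Bigl(\frac t{2r}\Bigr)^d\mu(\hat B_y)\leq o(1)+(1+o(1))\Xi(e),\qquad\text{where }\Xi(e)=\sup_{\beta\in I,\ h\in\R}e^{\beta h-\beta^2}H_e(h).
\]
The region $|y|\leq2R$ contributes at most $2^d$ to \eqref{eq_hat}. Using polar coordinates for $2R<t\leq2qR+L$, we obtain
\begin{equation}\label{eq_polar}
\fint_GW\leq d\,2^d\log q\,\Bigl(o(1)+(1+o(1))\fint_{S^{d-1}}\Xi\Bigr).
\end{equation}

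\emph{Step 3: the marginals are Gaussian.} Let $z,z'$ be independent with law $\mu$. By \eqref{eq_spread}, $|z|/\rho\to1$ in probability. Every cap of $B(0,\rho)$ cut off by a hyperplane at distance $\sqrt2\,d^{-1/24}\rho$ from $0$ lies in a ball of radius $\rho_1$. So \eqref{eq_spread} also shows that $z\cdot z'/\rho^2\to0$ in probability.

Consequently, for $e$ uniform on the sphere, $\sqrt d\,(e\cdot z,e\cdot z')/\rho$ converges in law to a standard Gaussian vector. Thus the first two moments of $e\mapsto H_e(h)$ tend to $\Psi(h)$ and $\Psi(h)^2$. By monotonicity in $h$ it follows that
\[
\fint_{S^{d-1}}\sup_h|H_e(h)-\Psi(h)|\dd e\to0.
\]
Fix $h_0>0$ and let $\beta\in I$. For $h\leq h_0$,
\[
e^{\beta h-\beta^2}H_e(h)\leq m(\beta_0)+e^{\beta_1h_0}\sup_h|H_e(h)-\Psi(h)|.
\]
For $h\geq h_0$ the left-hand side is at most $e^{-h_0}\int\exp((\beta_1+1)\sqrt d\,e\cdot z/\rho)\dd\mu(z)$. The average of this expression over the sphere is at most $e^{-h_0+(\beta_1+1)^2/2}$. We let $d\to\infty$, then $h_0\to\infty$, and then $\beta_0\to v/q$. By Lemma~\ref{lem_m}, $m(v/q)\leq m(u_\infty/q)$, so (2) follows from \eqref{eq_polar}.
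\end{proof}

\subsection{A Sharp Weighted Isoperimetric Inequality}

From now on we consider families $(W_R)_R$ in which $W_R$ is a weight at scale $R$ and only finitely many $W_R$ are nonzero.

\begin{lem}\label{lem_isoweight}
Let $W_R$ be $q$-weights, let $R_0$ be a scale and let $0\leq g\in\BV(\R^d)$. Then
\[
\sum_{R\geq R_0}\frac d{2R}\int gW_R\leq(q^2\kappa+o(1))\,\Gamma\Bigl(\var g+\frac{d^{4/3}}{R_0}\int g\Bigr).
\]
\end{lem}
\begin{proof}
Let $G$ lie in a ball of radius $d^{-1/3}R_0$, with $|G|=\omega_ds^d>0$. Put $u_R=s\sqrt d/(2R)$. By \eqref{eq_iso} and Lemma~\ref{lem_profile}, for each fixed $K>1$,
\begin{align*}
\sum_{R\geq R_0}\frac d{2R}\int_GW_R
&\leq\frac{P(G)}{\sqrt d}\sum_{R\geq R_0}u_R\fint_GW_R\\
&\leq\Gamma P(G)\Bigl(\log q\sum_Ru_R\,m(u_R/q)+\frac CK+o(1)\Bigr).
\end{align*}
Here the scales with $u_R\notin[1/K,K]$ account for the term $C/K$. The numbers $u_R$ form a geometric progression with ratio $q$, and $m$ is nonincreasing. So the last sum is at most $q^2\kappa/(q-1)$. Since $\log q\leq q-1$ and $K$ is arbitrary, we arrive at the bound $(q^2\kappa+o(1))\Gamma P(G)$.

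For a general set $G$, apply this to $G\cap B(w,d^{-1/3}R_0)$, integrate over $w$ and use \eqref{eq_average}. This proves the lemma for $g=1_G$. The coarea formula gives the general case.
\end{proof}

\subsection{Summing over the Scales}

Lemma~\ref{lem_isoweight} concerns the scales above a given one. The next lemma lets us cut a level set into pieces, each with its own smallest scale, at negligible cost.

\begin{lem}\label{lem_sparse}
Let $W_R$ be $8$-weights and put $A^\pm_{t,R}=\Omega^\pm_{t,R}\cap\{W_R>d^{-7}2^d\}$. Then for both signs
\[
\sum_R\frac1R\int_0^\infty|E_t^\pm\cap N_\tau(A^\pm_{t,R})|\dd t\lesssim d^{-3/2}\sqrt{\log d}\,\var f.
\]
\end{lem}
\begin{proof}
Fix $R$ and let $H=N_{2\tau}(\{W_R>d^{-7}2^d\})$. Increase the radius of every ball in the definition of $W_R$ by $2\tau$. This changes the volumes by a factor of at most $2$, so it produces a $9$-weight that exceeds $d^{-7}2^{d-1}$ on $H$. By Lemma~\ref{lem_profile}(1),
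\[
|H\cap B(w,L)|\leq\omega_ds^d\quad\text{for all }w,\qquad\text{where }s=CR\sqrt{\log d/d}\leq L/2.
\]
For $G\subset H$ apply \eqref{eq_iso} to $G\cap B(w,L)$ and use \eqref{eq_average}. This gives $|G|\leq\frac sdP(G)+\frac12|G|$. With $\rho=4s/d$ we therefore have
\begin{equation}\label{eq_sparseiso}
|G|\leq\frac\rho2P(G)\qquad\text{for all }G\subset H.
\end{equation}

Fix $t$ such that $E=E_t^+$ has finite perimeter, and define
\[
\Theta(\rho)=\min_{S\subset\R^d}\Bigl(P(S)+\frac{|E\triangle S|}\rho\Bigr).
\]
The minimum exists because $E$ is bounded and intersecting with a large ball does not increase the functional. The function $\Theta$ is nonincreasing, with values in $[0,P(E)]$. Let $S^+$ be a minimizer and let $S^-$ be its complement. Using $S^+$ as a competitor for $\Theta(2\rho)$ shows
\begin{equation}\label{eq_theta}
|E\triangle S^+|\leq2\rho\,(\Theta(\rho)-\Theta(2\rho)).
\end{equation}

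Let $A=A^\pm_{t,R}$ and $v(x)=|S^\pm\cap N_x(A)|$ for $\tau\leq x\leq2\tau$. We compare $S^+$ with the set obtained by moving $S^\pm\cap N_x(A)$ to $S^\mp$. For almost every $x$, minimality gives $P(S^+;N_x(A))\leq v'(x)+v(x)/\rho$. Together with \eqref{eq_sparseiso},
\[
\frac2\rho v(x)\leq P(S^\pm\cap N_x(A))\leq2v'(x)+\frac1\rho v(x).
\]
Hence $v(\tau)\leq e^{-\tau/(2\rho)}v(2\tau)$. We have $\tau/(2\rho)\geq d^{1/7}$, so with \eqref{eq_theta} we conclude
\[
|E_t^\pm\cap N_\tau(A)|\leq e^{-d^{1/7}}|E_t^\pm\cap N_{2\tau}(\Omega^\pm_{t,R})|+4\rho\,(\Theta(\rho)-\Theta(2\rho)).
\]
Divide by $R$, sum over $R$ and integrate over $t$. The first term is controlled by \eqref{eq_carleson}. In the second, $\rho/R=Cd^{-3/2}\sqrt{\log d}$ does not depend on $R$, and the differences of $\Theta$ add up to at most $nP(E_t^+)$. The coarea formula finishes the proof.
\end{proof}

\begin{pro}\label{pro_sum}
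\leavevmode
\begin{enumerate}
\item If $W_R$ are $8$-weights with $W_R\lesssim d^{2/3}2^d$, then $\sum_R\frac dR\int D_R^\pm W_R\leq o(1)\Gamma\var f$.
\item If $W_R$ are $q$-weights, then $\sum_R\frac d{2R}\int D_R^+W_R\leq(q^2\kappa+o(1))\Gamma\var f$.
\end{enumerate}
\end{pro}
\begin{proof}
By \eqref{eq_carleson}, the sets $\{W_R\leq d^{-7}2^d\}$ contribute $\lesssim2^d\var f=o(1)\Gamma\var f$. It remains to estimate
\[
\int_0^\infty\sum_R\frac d{2R}\int_{E_t^\pm\cap A^\pm_{t,R}}W_R\dd t.
\]
In case (1), Lemma~\ref{lem_sparse} bounds this by $Cd^{1/6}\sqrt{\log d}\,2^d\var f=o(1)\Gamma\var f$.

In case (2) fix a regular value $t$ of $f$, write $E=E_t^+$, and put
\[
\chi_R=\bigl(1-\dist(\cdot,A^+_{t,R})/\tau\bigr)_+,\qquad\phi_R=\chi_R\prod_{R'<R}(1-\chi_{R'}),
\]
where $\chi_R=0$ if $A^+_{t,R}$ is empty. Then
\[
\chi_R\leq\sum_{R_0\leq R}\phi_{R_0}\leq1,\qquad\sum_R|\nabla\phi_R|\leq2\sum_R|\nabla\chi_R|.
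\]
We apply Lemma~\ref{lem_isoweight} to each function $1_E\phi_{R_0}$ and recall that $1/\tau=10d^{4/3}/R$. This gives
\begin{align*}
\sum_R\frac d{2R}\int_{E\cap A^+_{t,R}}W_R
&\leq\sum_{R_0}\sum_{R\geq R_0}\frac d{2R}\int1_E\phi_{R_0}W_R\\
&\leq(q^2\kappa+o(1))\Gamma\Bigl(P(E)+21d^{4/3}\sum_R\frac{|E\cap N_\tau(A^+_{t,R})|}R\Bigr).
\end{align*}
Integrate over $t$. By Lemma~\ref{lem_sparse}, the integral of the last bracket is at most $(1+Cd^{-1/6}\sqrt{\log d})\var f$.
\end{proof}

\section{Unions of Balls}\label{sec_balls}

In the first two subsections $d\geq2$ is arbitrary.

\subsection{Balls of Large Density}

We use the Poincar\'e inequality of Acosta and Dur\'an \cite{AD}: on a bounded convex domain $\Omega$,
\[
\int_\Omega\Bigl|g-\fint_\Omega g\Bigr|\leq\tfrac12\operatorname{diam}(\Omega)\int_\Omega|\nabla g|.
\]
By approximation it implies
\begin{equation}\label{eq_convex}
\min\{|\Omega\cap E|,|\Omega\setminus E|\}\leq\tfrac12\operatorname{diam}(\Omega)P(E;\Omega).
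\end{equation}

\begin{lem}\label{lem_half}
Let $E$ be a bounded open set with smooth boundary. Let $V$ be the union of $E$ and finitely many balls $A$ with $|A\cap E|\geq|A|/2$. Then $\Hm(\partial V)\lesssim d\,3^{d/2}P(E)$.
\end{lem}
\begin{proof}
It suffices to estimate $\Sigma=\partial V\setminus\overline E$. Almost every $x\in\Sigma$ lies on the boundary of exactly one of the balls. Let $\mathbf n$ be its outer normal at $x$. Let $A_x=B(x-\rho_x\mathbf n,\rho_x)$ be the smallest ball of this form in which $E$ has density at least $1/2$. Since $x\notin\overline E$, we have $\rho_x>0$ and the density is exactly $1/2$. Also $A_x\subset V$.

By \eqref{eq_cap}, the convex set $\Omega_x=A_x\cap B(x,\sqrt3\rho_x)$ fills at least $3/4$ of $A_x$. So \eqref{eq_convex} gives
\[
\Hm(\partial E\cap\Omega_x)\geq\omega_d\rho_x^{d-1}/4.
\]
Fix $z$ and let $\Sigma_z=\{x\in\Sigma:z\in\Omega_x\}$. For $x\in\Sigma_z$ the segment $[z,x)$ lies in $V$, so every ray from $z$ meets $\Sigma_z$ at most once. Since $|x-z|^2\leq2\rho_x(x-z)\cdot\mathbf n$, the radial projection from $\Sigma_z$ to the unit sphere around $z$ has Jacobian
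\[
\frac{(x-z)\cdot\mathbf n}{|x-z|^d}\geq\frac1{2\rho_x|x-z|^{d-2}}\geq3^{-d/2}\rho_x^{1-d}.
\]
Thus $\int_{\Sigma_z}\rho_x^{1-d}\dd\Hm(x)\leq3^{d/2}d\omega_d$, and by Fubini's theorem
\[
\Hm(\Sigma)\leq\frac4{\omega_d}\int_{\partial E}\int_{\Sigma_z}\rho_x^{1-d}\dd\Hm(x)\dd\Hm(z)\leq4d\,3^{d/2}P(E).\qedhere
\]
\end{proof}

\subsection{From Perimeter to Volume}

For a Borel set $Z\subset\R^d$ define
\[
I_R(Z)=\int\max\{f_B-a(B):B\in\B_R,\ y\in B^\circ,\ y_B^*\in Z\}\dd y,
\]
with $\max\emptyset=0$. Define $I_R^\pm(Z)$ in the same way with $\delta^\pm(B)$ in place of $f_B-a(B)$. Then
\begin{equation}\label{eq_split}
I_R(Z)\leq I_R^+(Z)+6I_R^-(\R^d).
\end{equation}
A map $\pi:\R^d\to\R^d$ is \emph{monotone} if $(\pi(z)-\pi(z'))\cdot(z-z')\geq0$ for all $z,z'$.

\begin{pro}\label{pro_div}
Let $0\leq\gamma\leq1$. For each scale let $Z_R$ be a Borel set and let $\pi_R$ be a smooth monotone map with
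\begin{equation}\label{eq_pi}
|\pi_R(z)-z|\leq\gamma R,\qquad\Div\pi_R\leq\gamma d+d\,1_{Z_R}.
\end{equation}
Then the function $F$ from \eqref{eq_F} satisfies
\[
\var F\leq C2^d\var f+\bigl(1+C\gamma+Cd^{-1/3}\bigr)\sum_R\frac d{2R}\bigl(I_R(\R^d)+I_R(Z_R)\bigr).
\]
\end{pro}
\begin{proof}
Fix a regular value $\lambda>0$ of $f$. Let $U$ be the union of the balls $B\in\B$ with $f_B>\lambda$. Let $V$ be the union of $E_\lambda^+$ and the balls $B'$ with $a(B)>\lambda$. Then $\{F>\lambda\}=U\cup V$, and
\[
P(U\cup V)\leq\Hm(\partial V)+\Hm(\partial U\setminus\overline V).
\]
Lemmas~\ref{lem_comparison} and~\ref{lem_half} give
\begin{equation}\label{eq_V}
\Hm(\partial V)\lesssim d\,3^{d/2}P(E_\lambda^+).
\end{equation}

\emph{Step 1: shrinking the balls.} Let $U_R$ be the union of the balls $B^\circ$ with $B\in\B_R$ and $f_B>\lambda$. Write $\Delta(y)=\dist(y,\R^d\setminus U)$, so that $\Delta>\eps R$ on $U_R$. Put
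\[
\Sigma_R=\{y\in\partial U_R\setminus\overline V:\Delta(y)=\eps R\}.
\]
Almost every $x\in\partial U\setminus\overline V$ lies on the boundary of exactly one ball $B$ that forms $U$, say $B\in\B_R$. Consider the segment of length $\eps R$ from $x$ towards the center of $B$. For each of its points, $x$ is the unique nearest point of $\R^d\setminus U$. Hence these segments are pairwise disjoint, and each of them either meets $\partial V$ or ends in $\Sigma_R$. On $B\setminus B^\circ$ the radial projection onto $\partial B$ is $(1-\eps)^{-1}$-Lipschitz. Therefore
\begin{equation}\label{eq_shrink}
\Hm(\partial U\setminus\overline V)\leq(1-\eps)^{1-d}\Bigl(\Hm(\partial V)+\sum_R\Hm(\Sigma_R)\Bigr).
\end{equation}

\emph{Step 2: the divergence theorem.} Fix $R$ and write $U_R=\bigcup_iB(c_i,r_i)$ with distinct balls. The power cells
\[
P_i=\{y:|y-c_i|^2-r_i^2<|y-c_j|^2-r_j^2\text{ for all }j\neq i\}
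\]
are disjoint convex polyhedra that cover $\R^d$ up to a null set, and $U_R\cap P_i=B(c_i,r_i)\cap P_i$. Put
\[
X_i(y)=y-\pi_R(2c_i-y),\qquad\chi=(1-\Delta/R)_+.
\]
These fields have the following properties.
\begin{itemize}
\item On $\overline{B(c_i,r_i)}$ we have $|X_i|\leq5R$ and $\Div X_i=d+(\Div\pi_R)(2c_i-y)\geq0$.
\item On $\partial B(c_i,r_i)$, with outer normal $\mathbf n$, we have $X_i\cdot\mathbf n\geq2r_i-\gamma R\geq(2-2\eps-\gamma)R\geq R/5$.
\item On a common face of $P_i$ and $P_j$, the outer normal of $P_i$ is a positive multiple of $c_j-c_i$. By monotonicity,
\[
(X_i-X_j)\cdot(c_j-c_i)=\bigl(\pi_R(2c_j-y)-\pi_R(2c_i-y)\bigr)\cdot(c_j-c_i)\geq0.
\]
\end{itemize}
Apply the divergence theorem to $\chi X_i$ on $(B(c_i,r_i)\cap P_i)\setminus\overline V$ and sum over $i$. Outside $\partial V$, the total flux through the faces is nonnegative, and so is the flux through each piece of a sphere. On $\Sigma_R$ we have $\chi=1-\eps$. A point of $\partial V$ belongs to the reduced boundary of at most two of the domains. Since $|\nabla\chi|\leq1/R$, we obtain
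\begin{align*}
(1-\eps)(2-2\eps-\gamma)R\,\Hm(\Sigma_R)
&\leq(d+\gamma d+5)\,|U_R\setminus V|+d\,|U_R'\setminus V|\\
&\quad+10R\,\Hm(\partial V\cap\{\eps R\leq\Delta\leq R\}).
\end{align*}
Here $U_R'$ is the set of all $y$ for which there is a ball $B\in\B_R$ with $f_B>\lambda$, $y\in B^\circ$ and $y_B^*\in Z_R$.

\emph{Step 3: summation.} Each point satisfies $\eps R\leq\Delta\leq R$ for at most $C\log(2d)$ scales. So by \eqref{eq_V} and \eqref{eq_shrink}, all the terms involving $\partial V$ contribute at most $Cd\log(2d)3^{d/2}P(E_\lambda^+)\lesssim2^dP(E_\lambda^+)$.

Fix $y$. Among the balls $B\in\B_R$ with $y\in B^\circ$ and $y_B^*\in Z_R$, take one with the largest average. If $y\in U_R'\setminus V$, then $\lambda<f_B$. Also $\lambda\geq a(B)$, because $y\in B^\circ\subset B'$. Thus $\int_0^\infty|U_R'\setminus V|\dd\lambda\leq I_R(Z_R)$. In the same way $\int_0^\infty|U_R\setminus V|\dd\lambda\leq I_R(\R^d)$. Finally $(1-\eps)^{-d}\leq1+Cd^{-1/3}$, and the coarea formula completes the proof.
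\end{proof}

\subsection{Contracting the Antipodes}

The choice $\pi_R=\mathrm{id}$ and $Z_R=\R^d$ in Proposition~\ref{pro_div} loses a factor $2$. We now construct maps for which $I_R^+(Z_R)$ is negligible.

\begin{lem}\label{lem_map}
For large $d$ and every scale $R$ there are a Borel set $Z_R$, a smooth monotone map $\pi_R$ that satisfies \eqref{eq_pi} with $\gamma=25d^{-1/3}$, and a $q$-weight $W\lesssim d^{2/3}2^d$ such that $I_R^+(Z_R)\leq\int D_R^+W$.
\end{lem}
\begin{proof}
We define sets $\R^d=Z^1\supset Z^2\supset\dots\supset Z^{J+1}$ recursively. Given $Z^j$, select for each $y$ a ball $B_y$ that attains the maximum in the definition of $I_R^+(Z^j)$, provided there is an admissible ball. Let $W^j$ be the weight of this selection. Let $\mu_j$ be the image of the measure $\mathrm dy/|B_y|$ under $y\mapsto y^*$. Put
\[
Z^{j+1}=\{z:(\mu_1+\dots+\mu_j)(B(z,2L))\leq\Lambda\}.
\]
With $Z_R=Z^{J+1}$ and $W=\frac1J\sum_{j=1}^JW^j$ we have
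\[
I_R^+(Z_R)\leq\frac1J\sum_{j=1}^JI_R^+(Z^j)=\int D_R^+W.
\]

Fix $z$. By \eqref{eq_far}, $W^i(z)\leq\mu_i(B(z,L))+e^{-c_0d^{1/3}}\Lambda$ for each $i$. Let $j$ be the last index, if there is one, for which the $j$th selection has an antipode $p\in B(z,L)$. Then $p\in Z^j$, so
\[
\sum_{i<j}\mu_i(B(z,L))\leq\sum_{i<j}\mu_i(B(p,2L))\leq\Lambda.
\]
Since $W^j\leq\Lambda$, it follows that $JW(z)\leq2\Lambda+Je^{-c_0d^{1/3}}\Lambda\lesssim\Lambda$. This is the asserted bound on $W$.

To construct $\pi_R$, put
\[
\beta=\frac{d^{4/3}}{R^2},\qquad\mu=\frac{e^{5d^{2/3}}}\Lambda\sum_{j=1}^J\mu_j,\qquad S(z)=1+\int e^{-\beta|z-p|^2}\dd\mu(p),\qquad\pi_R(z)=z+\frac{\nabla S(z)}{2\beta S(z)}.
\]
For fixed $z$, let $p$ be a random point with law $S(z)^{-1}(\delta_z+e^{-\beta|z-p|^2}\mu)$. Differentiation gives
\[
\pi_R(z)=\mathbb Ep,\qquad D\pi_R(z)=S(z)^{-1}\mathrm{Id}+2\beta\operatorname{Cov}(p).
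\]
So $\pi_R$ is monotone. By \eqref{eq_basic} we have $\mu_j(B(z,t))\leq(1+t/(2R))^d\Lambda\leq e^{dt/(2R)}\Lambda$. Since $dt/(2R)\leq\beta t^2/4+d^{2/3}/4$,
\[
\int e^{-\beta|z-p|^2/2}\dd\mu_j(p)\leq\Lambda\int_0^\infty\beta t\,e^{-\beta t^2/2+dt/(2R)}\dd t\leq2e^{d^{2/3}/4}\Lambda.
\]
Jensen's inequality now gives
\[
\exp\Bigl(\frac\beta2\mathbb E|p-z|^2\Bigr)\leq1+\int e^{-\beta|z-p|^2/2}\dd\mu(p)\leq e^{6d^{2/3}}.
\]
Thus $\beta\,\mathbb E|p-z|^2\leq12d^{2/3}$. It follows that $|\pi_R(z)-z|\leq\sqrt{12}\,d^{-1/3}R$ and $\Div\pi_R\leq d/S+24d^{2/3}$. We have $S\geq1$ everywhere, and $S(z)\geq e^{5d^{2/3}-4\beta L^2}=e^{d^{2/3}}$ for $z\notin Z_R$. This proves \eqref{eq_pi}.
\end{proof}

The term $I_R^-$ is negligible because we had $J$ choices for the comparison ball.

\begin{lem}\label{lem_holes}
For every $d\geq2$ and every scale $R$ there is an $8$-weight $W\lesssim d^{2/3}2^d$ such that $I_R^-(\R^d)\leq\int D_R^-W$.
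\end{lem}
\begin{proof}
For each $y$ select a ball $B$ that attains the maximum in $I_R^-(\R^d)$. Since $y\in B^\circ\subset B_j$, each map $y\mapsto B_j$ is a selection with ratio $8$. Let $W$ be the average of the weights of these $J$ selections. The definition of $B'$ gives $I_R^-(\R^d)\leq\int D_R^-W$.

The antipodes of $y$ in $B_1,\dots,B_J$ have mutual distances at least $2R/J\geq2L$. So for given $z$, at most one of them lies in $B(z,L)$. By \eqref{eq_basic} these terms contribute at most $\Lambda$ to $JW(z)$. By \eqref{eq_far} the others contribute at most $Je^{-c_0d^{1/3}}\Lambda\lesssim\Lambda$.
\end{proof}

\subsection{Conclusion}\label{subsec_end}

\begin{proof}[Proof of Proposition~\ref{pro_finite}]
Let $F$ be given by \eqref{eq_F}. Selecting a maximizing ball at each point, we find $q$-weights $W_R$ with
\[
I_R^+(\R^d)=\int D_R^+W_R.
\]
All weights that occur vanish at the scales with $\B_R=\emptyset$.

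For arbitrary $d\geq2$, apply Proposition~\ref{pro_div} with $\pi_R=\mathrm{id}$, $Z_R=\R^d$ and $\gamma=0$. Every weight is bounded by $\Lambda$. So \eqref{eq_split}, Lemma~\ref{lem_holes} and \eqref{eq_carleson} give
\[
\var F\lesssim2^d\var f+d\Lambda\sum_R\frac1R\int(D_R^++D_R^-)\lesssim d^82^d\var f.
\]

For large $d$, apply Proposition~\ref{pro_div} with the maps from Lemma~\ref{lem_map}. By \eqref{eq_split},
\[
\var F\leq C2^d\var f+(1+o(1))\sum_R\frac d{2R}\bigl(I_R^+(\R^d)+I_R^+(Z_R)+12I_R^-(\R^d)\bigr).
\]
By Proposition~\ref{pro_sum}(2), the terms $I_R^+(\R^d)$ contribute at most $(q^2\kappa+o(1))\Gamma\var f$. By Lemmas~\ref{lem_map} and~\ref{lem_holes} and Proposition~\ref{pro_sum}(1), the other two kinds of terms contribute $o(1)\Gamma\var f$. Since $2^d=o(1)\Gamma$, the proof is complete.
\end{proof}

\end{document}
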